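\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\PA}{\mathsf{PA}}
\newcommand{\ID}{\mathsf{I\Delta_0}}
\newcommand{\EA}{\mathsf{I\Delta_0{+}exp}}
\newcommand{\WS}{\mathsf{WS1S}}
\newcommand{\ZF}{\mathsf{ZF}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\DC}{\mathsf{DC}}
\newcommand{\SSy}{\mathrm{SSy}}
\newcommand{\LR}{L(\mathbb{R})}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[No Borel model of arithmetic codes every set]{No Borel model of arithmetic codes every set of natural numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper concerns the sets of natural numbers which can be coded in a Borel model of arithmetic. Kanovei asked whether one such model can code all of them. We show that it cannot, even if the model is only analytic and satisfies only bounded induction. In fact, a single function eventually dominates every function which the model codes. The proof regards each element of the model as a generalized quantifier on the natural numbers. Absoluteness makes these quantifiers Borel, and the linearity test of Blum, Luby and Rubinfeld then shows that they are close to quantifiers which inspect only finitely many numbers. A nonstandard element cannot behave in this way. Finally, we show that $\ZF+\DC$, if consistent, does not prove that there is any model of arithmetic which codes every set, nor that every decidable complete theory has an $\omega$-saturated model.
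\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

Standard systems are among the basic invariants of models of arithmetic. Each element of a model codes a set of natural numbers by means of its binary digits in the standard places, and the standard system is the collection of all the sets so coded.\footnote{See Kossak-Schmerl \cite{KS}. Scott \cite{Scott} characterized the countable standard systems by the closure conditions which now define a \emph{Scott set}. Knight-Nadel \cite{KN} extended this to cardinality $\aleph_1$, and Wang \cite{Wang} constructs non-trivial standard systems of cardinality continuum.} An ultrapower of the natural numbers by a non-principal ultrafilter codes every set, but it is not an explicit object. On the other hand, every completion of Peano arithmetic $\PA$ has Borel models of cardinality continuum.\footnote{This is due to H.~Friedman. See Steinhorn \cite{Steinhorn}.} Kanovei asked whether there is a Borel model of $\PA$ which codes every set. Woodin asked, more generally, whether every Borel Scott set is the standard system of a Borel model.\footnote{For these questions and their background, see the problem lists in \cite[Chapter 12]{KS} and Montalb\'an-Nies \cite{MN}.} We answer Kanovei's question in the negative (Theorem~\ref{thm:main}). Since $P(\omega)$ is a Borel Scott set, this answers Woodin's question in the negative as well.

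The interest of the result is not confined to arithmetic. Every $\omega$-saturated model of $\PA$ codes every set, so the result shows that $\omega$-saturated models of countable theories cannot in general be taken to be Borel. A version of the same argument shows that their existence cannot be proved from dependent choice, even for a decidable theory (Theorem~\ref{thm:choice}, Corollary~\ref{cor:saturation}).

One step of the proof has a parallel in Walsh's work on generalized quantifiers.\footnote{\cite{Walsh}. See in particular Theorem~8.1 and Corollary~13.1(1) there. Walsh builds on preservation theorems of Feferman \cite{Feferman} and Marker \cite{Marker}.} Walsh shows that a quantifier which is invariant under extensions of Henkin models has both an existential and a universal definition. He infers by Souslin's Theorem that it is Borel, and hence that probability theory applies to it. We apply Souslin's Theorem to the quantifiers ``$a$ belongs to the code of $X$,'' where $a$ is an element of a nonstandard model and $X$ ranges over sets of natural numbers. In our setting the two definitions are supplied by the theorem on Diophantine representation, rather than by Feferman's theorem. Once probability is available, we pass from constraints to definability: these quantifiers nearly respect symmetric difference, and this forces them to be nearly definable from finitely many numbers.

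In \S\ref{sec:henkin} we describe the Henkin models at issue, and in \S\ref{sec:presentations} we discuss presentations and absoluteness. The main theorems are stated in \S\ref{sec:statement}, where we also compare them with earlier work, and they are applied in \S\ref{sec:applications}. The proofs occupy the rest of the paper. Their common core is in \S\S\ref{sec:quantifiers}-\ref{sec:codings}, and they are completed in \S\S\ref{sec:proofmain}-\ref{sec:proofchoice}. Some questions are collected in \S\ref{sec:further}.

\section{Henkin models and their standard systems}\label{sec:henkin}

The argument needs very little of arithmetic, and the following definition isolates what it does need.

\begin{defn}\label{defn:henkin} (Inductive Henkin models).

An \emph{inductive Henkin model} is a triple $\mathcal{A}=(A,<,S)$ such that:
\begin{enumerate}[leftmargin=*]
\item $(A,<)$ is a linear order with a least element $0$, every element $a$ has an immediate successor $a+1$, and every element other than $0$ has an immediate predecessor.
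\item $S$ is a collection of subsets of $A$.
\item\label{defn:henkin:3} Every non-empty subset of $A$ which is defined by a quantifier-free formula in order, successor and membership, with parameters from $A$ and $S$, has a least element.
\end{enumerate}
We identify $\omega$ with an initial segment of $A$, and we call $\mathcal{A}$ \emph{nonstandard} if $A\neq\omega$. The \emph{standard system} of $\mathcal{A}$ is $\SSy(\mathcal{A})=\{X\cap\omega: X\in S\}$. It is \emph{full} if it is equal to $P(\omega)$.
\end{defn}

\begin{ex}\label{ex:ws} (Weak monadic arithmetic).

Let $\WS$ be the complete theory of the two-sorted structure consisting of $(\omega,<)$, its finite subsets, and membership. This theory is decidable.\footnote{B\"uchi \cite{Buchi}.} Each of its models becomes an inductive Henkin model when we identify sets with their extensions.
\end{ex}

\begin{ex}\label{ex:arith} (Models of arithmetic).

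Let $\ID$ be arithmetic with induction for bounded formulas, and let $\mathsf{exp}$ say that exponentiation is total. If $M\models\EA$, then each $x$ in $M$ \emph{codes} the set of those $a$ in $M$ for which $\lfloor x/2^a\rfloor$ is odd. These sets make $(M,<)$ into an inductive Henkin model. Its standard system is
\begin{equation}
\SSy(M)=\big\{\{n\in\omega: M\models \lfloor x/2^n\rfloor\mbox{ is odd}\}: x\in M\big\}.
\end{equation}
We use the same equation to define $\SSy(M)$ when $M$ is merely a model of $\ID$.
\end{ex}

The next proposition is well known.

\begin{prop}\label{prop:cut} (Passing to an exponential cut).

Suppose that $M$ is a nonstandard model of $\ID$. Then $\SSy(M)$ is closed under joins and Turing reducibility. Further, there are elements $c_0<c_1<\cdots$ such that $M'=\{x: \exists k\; x<c_k\}$ is a nonstandard model of $\EA$ with $\SSy(M')=\SSy(M)$.
\end{prop}

\begin{proof}
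By McAloon's theorem, every countable nonstandard model of $\ID$ has a nonstandard initial segment which satisfies $\PA$.\footnote{\cite{McAloon}.} This segment has the same standard system, because $x$ and its remainder modulo $2^c$ have the same standard digits when $c$ is nonstandard. Standard systems of nonstandard models of $\PA$ have the stated closure properties. So the first claim follows by considering countable elementary submodels of $M$.

One such submodel also provides a nonstandard $c_0$ for which all the $c_{k+1}=2^{c_k}$ exist. The resulting cut $M'$ is closed under exponentiation and inherits bounded induction. Reduction modulo $2^{c_0}$ shows that it has the same standard system as $M$.
\end{proof}

\section{Presentations and absoluteness}\label{sec:presentations}

\begin{defn}\label{defn:presentation} (Analytic and Borel presentations).

An \emph{analytic presentation} of a model $M$ of $\ID$ is a surjection $\pi:D\rightarrow M$, where $D$ is an analytic subset of a Polish space, such that the preimages of the order and of the graphs of addition and multiplication are analytic. It is a \emph{Borel presentation} if $D$ and these three preimages are Borel.
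\end{defn}

A Borel model in the narrowest sense is one with a bijective Borel presentation. We do not require $\pi$ to be injective, nor do we require all definable relations to be Borel. So a definable relation is on its face only projective, and it is not clear that it is measurable. The relations which we need, however, are invariant under extensions of models of $\EA$, and they have the existential and universal definitions which go with such invariance.

\begin{prop}\label{prop:absolute} (Bounded relations and their complements are analytic).

Suppose that $\pi:D\rightarrow M$ is an analytic presentation of a model of $\EA$. Suppose that $\varphi(\overline{x})$ is a bounded formula in the language with exponentiation, possibly with parameters. Then the relations defined by $\varphi$ and by $\neg\varphi$ both have analytic preimages under $\pi$.
\end{prop}

\begin{proof}
Over $\EA$, the formula $\varphi$ is equivalent to a $\Sigma_1$-formula in the language without exponentiation. Gaifman and Dimitracopoulos showed that, over $\EA$, every such formula is equivalent to an existential one.\footnote{\cite{GD}. This is the formalized Matiyasevich-Robinson-Davis-Putnam Theorem.} By linearity of the order we can remove negations. By adding variables we can arrange that all atomic formulas have one of the forms $x<y$, $x+y=z$, $xy=z$, with $0$ and $1$ treated as parameters. Analytic sets are closed under finite unions, intersections and products, and under sections and projections. Hence the preimage of $\varphi$ is analytic. The same reasoning applies to $\neg\varphi$.
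\end{proof}

Borel models can code many sets. The following is an instance of the familiar construction of models from a perfect set of generators, and we include it for use in \S\ref{sec:applications}.

\begin{prop}\label{prop:uncountable} (Borel models with uncountable standard systems).

Every completion $T$ of $\PA$ has a model with a Borel presentation and an uncountable standard system.
\end{prop}

\begin{proof}
Fix a countable $K\models T$ and a nonstandard $c$ in $K$, and enumerate the formulas with parameters from $K$. Call a definable subset of $[0,2^c)^m$ \emph{wide} if its density, computed in $K$, exceeds some positive standard rational. We choose wide sets $Y_n$ of tuples $(x_s: s\in 2^n)$ such that:
\begin{enumerate}[leftmargin=*, label=(\roman*)]
\item If one takes a tuple in $Y_{n+1}$ and selects one of $x_{s0},x_{s1}$ for each $s\in 2^n$, then the result is in $Y_n$.
\item For some standard $k$, the lowest $k$ digits of each $x_s$ are constant on $Y_n$, and they are different for different $s$.
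\item Each of the first $n$ formulas, applied to any of the variables $x_s$, has a constant truth value on $Y_n$.
\end{enumerate}
To obtain (i), double the variables one at a time. By the Cauchy-Schwarz inequality, each doubling takes a set of density $\delta$ to one of density at least $\delta^2$. The $m$-tuples in which two entries share their lowest $k$ digits have density at most $m^2 2^{-k}$, so for large standard $k$ we can discard them and remain wide. We then obtain (ii) and (iii) by passing to a wide piece of a finite partition.

For distinct $\eta_1,\ldots,\eta_\ell$ in $2^\omega$, the truth value of $\varphi(x_{\eta_1\upharpoonright n},\ldots,x_{\eta_\ell\upharpoonright n})$ on $Y_n$ is independent of $n$, once the restrictions are distinct and $\varphi$ is among the first $n$ formulas. These values form a complete type over $K$ in variables $(x_\eta:\eta\in 2^\omega)$, and they are locally constant in the $\eta_i$. Hence the Skolem hull of a realization has a Borel presentation by pairs consisting of a Skolem term over $K$ and a tuple from $2^\omega$. By (i) and (ii), distinct $x_\eta$ have distinct standard digits.
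\end{proof}

\section{Statement of main results}\label{sec:statement}

We begin with the answer to Kanovei's question.

\begin{thm}\label{thm:main} (Analytic models do not have full standard systems).

Suppose that $M$ is a nonstandard model of $\ID$ with an analytic presentation. Then $\SSy(M)\neq P(\omega)$. In particular, no Borel model of $\PA$ has a full standard system.
\end{thm}

Such a standard system is in fact small in several senses.

\begin{thm}\label{thm:small} (Grades of smallness for standard systems).

Suppose that $M$ is a nonstandard model of $\ID$ with an analytic presentation. Then:
\begin{enumerate}[leftmargin=*]
\item\label{thm:small:1} $\SSy(M)$ is analytic, null and meager.
\item\label{thm:small:2} There is a function $g:\omega\rightarrow\omega$ which eventually dominates every function whose graph is in $\SSy(M)$.
\item\label{thm:small:3} Every perfect binary tree in $\SSy(M)$ has a branch which is not in $\SSy(M)$.
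\end{enumerate}
\end{thm}

In $\ZFC$ one cannot replace ``analytic'' by ``$\Delta^1_2$'' in these theorems. If $V=L$, there is a $\Delta^1_2$ non-principal ultrafilter, and the associated ultrapower has a $\Delta^1_2$ presentation. But it is consistent that Theorem~\ref{thm:main} holds far more widely, and no large cardinals are needed for this.

\begin{thm}\label{thm:choice} (Full standard systems after adding random reals).

Suppose that $V\models\ZFC$ and that $G$ is generic over $V$ for the measure algebra on $2^{\omega_1}$. Then in the model $\LR$ of $V[G]$, no nonstandard inductive Henkin model has a full standard system.
\end{thm}

We prove Theorems~\ref{thm:main}-\ref{thm:small} in \S\ref{sec:proofmain} and Theorem~\ref{thm:choice} in \S\ref{sec:proofchoice}.

The closest earlier results which I know of give two other obstacles to rich Borel models. First, Harrington and Shelah showed that a Borel linear order has no chain of type $\omega_1$.\footnote{\cite{HS}.} This excludes $\omega_1$-saturated Borel models of $\PA$, but fullness concerns only types without parameters. Second, suppose that codes for the sets of natural numbers can be chosen so as to respect the Boolean operations below a fixed nonstandard element. Then one obtains a non-principal ultrafilter, and this cannot be Borel. Hjorth and Nies used an obstacle of this kind to refute the Borel version of the Completeness Theorem for uncountable languages.\footnote{\cite{HN}.} But fullness does not provide such a coherent choice. Each identity between codes holds only up to a nonstandard bound which depends on the sets involved. The work below consists in getting by with this weaker information.

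In the other direction, Kanovei and Shelah showed in $\ZFC$ that there is a definable countably saturated elementary extension of the reals.\footnote{\cite{KanSh}.} Its integers have a full standard system. This is compatible with Theorem~\ref{thm:choice}, since their model is built from ultrafilters and need not belong to $\LR$.

\section{Applications to saturation and joint embedding}\label{sec:applications}

\begin{cor}\label{cor:saturation} (Limits on the existence of $\omega$-saturated models).
\begin{enumerate}[leftmargin=*]
\item No $\omega$-saturated model of $\ID$ has an analytic presentation.
\item If $\ZF$ is consistent, then so is $\ZF+\DC$ together with the statements that no model of $\PA$ has a full standard system and that $\WS$ has no $\omega$-saturated model.
\end{enumerate}
\end{cor}

\begin{proof}
For each $r\subseteq\omega$, the formulas which say that the standard digits of $x$ are given by $r$ are finitely satisfiable. Since the language is countable, they extend to a complete type without any use of choice. Hence an $\omega$-saturated model of $\ID$ has a full standard system, and so is nonstandard. The same holds for $\WS$, where the model is nonstandard because each of its sets is bounded and one of them includes $\omega$. Now apply Theorems~\ref{thm:main} and \ref{thm:choice}, recalling that the $\LR$ of a model of $\ZFC$ satisfies $\ZF+\DC$.
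\end{proof}

Any two models of a complete theory have a common elementary extension. This fails for Borel models, even if one of the two is countable.

\begin{cor}\label{cor:jep} (Failure of joint embedding).

Every completion $T$ of $\PA$ has a model $M$ with a Borel presentation and a countable model $K$ such that no model of $\ID$ with an analytic presentation embeds both $M$ and $K$.
\end{cor}

\begin{proof}
Take $M$ from Proposition~\ref{prop:uncountable}. Its standard system is analytic and uncountable, and so it contains all the branches of some perfect tree. By compactness, some countable $K\models T$ codes this tree. Embeddings preserve remainders modulo standard powers of two, and hence they preserve standard digits. So a common extension would code the tree and all of its branches, contrary to Theorem~\ref{thm:small}(\ref{thm:small:3}).
\end{proof}

\section{Quantifiers which almost respect addition}\label{sec:quantifiers}

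Let $\Omega=2^\omega$, regarded as a group under coordinatewise addition modulo $2$. We equip $\Omega$ and its finite powers with the coin-tossing measure. Let $\one$ be the constant sequence with value $1$, and let $\tau$ be the shift by two places, so that $(\tau t)(n)=t(n+2)$. Each of the maps
\begin{equation}\label{eqn:five}
(t,u)\;\longmapsto\; t,\quad u,\quad t+u,\quad \tau t,\quad t+\one
\end{equation}
from $\Omega^2$ to $\Omega$ is continuous and measure preserving.

By a \emph{quantifier} we mean a function $Q:\Omega\rightarrow\{0,1\}$, that is, a generalized quantifier of type $(1)$ on the domain $\omega$. Truth values are added modulo $2$. For finite $F\subseteq\omega$, the \emph{parity quantifier} $P_F$ is given by $P_F(t)=\sum_{n\in F}t(n)$. Two distinct parity quantifiers disagree on a set of measure $1/2$.

The following is the linearity test of Blum, Luby and Rubinfeld. We give the Fourier-analytic proof of Bellare, Coppersmith, H{\aa}stad, Kiwi and Sudan, which works on $\Omega$ just as it does on finite cubes.\footnote{\cite{BLR}, \cite{BCHKS}. Stability results for approximate homomorphisms have been used before in descriptive set theory, in the study of liftings of quotient algebras. See Farah \cite{Farah} and Kanovei-Reeken \cite{KR}.}

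\begin{prop}\label{prop:blr} (Almost additive quantifiers are almost parity quantifiers).

Suppose that $Q$ is a Borel quantifier, and that $Q(t+u)=Q(t)+Q(u)$ outside a set of measure at most $\varepsilon<1/2$. Then there is a finite $F$ such that $Q=P_F$ outside a set of measure at most $\varepsilon$.
\end{prop}

\begin{proof}
The functions $(-1)^{P_F}$ are the characters of $\Omega$, and they form an orthonormal basis of $L^2(\Omega)$. Let $c_F$ be the coefficients of $f=(-1)^Q$ in this basis, so that $\sum_F c_F^2=1$. The convolution $f\ast f$ has coefficients $c_F^2$. Hence
\begin{equation}
1-2\varepsilon\;\leq\;\iint f(t)f(u)f(t+u)\,dt\,du\;=\;\sum_F c_F^3\;\leq\;\sup_F c_F.
\end{equation}
The supremum is positive, and so it is attained because the coefficients are square summable. Finally, $Q$ and $P_F$ disagree on a set of measure $(1-c_F)/2$.
\end{proof}

\begin{prop}\label{prop:chain} (There is no infinite chain of predecessors).

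There is no sequence $Q_0,Q_1,\ldots$ of Borel quantifiers such that, for every $j$, each of the following holds outside a set of pairs $(t,u)$ of measure at most $1/7$:
\begin{align}
Q_j(t+u)&=Q_j(t)+Q_j(u),\label{eqn:add}\\
Q_{j+1}(\tau t)&=Q_j(t),\label{eqn:shift}\\
Q_j(t+\one)&=Q_j(t)+1.\label{eqn:neg}
\end{align}
\end{prop}

\begin{proof}
Suppose that there were such a sequence. By (\ref{eqn:add}) and Proposition~\ref{prop:blr}, choose finite sets $F_j$ such that $Q_j=P_{F_j}$ outside a set of measure at most $1/7$. Write $F+k$ for $\{n+k:n\in F\}$. Since $\tau$ preserves measure, (\ref{eqn:shift}) gives
\begin{equation}
P_{F_j}(t)=Q_j(t)=Q_{j+1}(\tau t)=P_{F_{j+1}}(\tau t)=P_{F_{j+1}+2}(t)
\end{equation}
outside a set of measure at most $3/7$. As $3/7<1/2$, we obtain the exact equality $F_j=F_{j+1}+2$. Hence $F_0=F_j+2j$ for every $j$, and so $F_0$ is empty. But then $Q_0(t)=Q_0(t+\one)=0$ outside a set of measure at most $2/7$, which contradicts (\ref{eqn:neg}).
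\end{proof}

\section{Codings and their segments of coherence}\label{sec:codings}

Throughout this section, $\mathcal{A}=(A,<,S)$ is a nonstandard inductive Henkin model. For $t$ in $\Omega$, let $e(t)=\{n:t(2n)=1\}$. The odd places of $t$ are held in reserve: in \S\ref{sec:proofchoice} they supply the extra randomness which is needed to choose a code for $e(t)$.

\begin{defn}\label{defn:coding} (Codings and segments of coherence).

A \emph{coding} is a partial map $t\mapsto X_t$ from $\Omega$ to $S$ such that $X_t\cap\omega=e(t)$ whenever $X_t$ is defined. Suppose that $p=(t,u)$ and that the coding is defined at the five points in (\ref{eqn:five}). The \emph{segment of coherence} $I(p)$ is the set of all $a$ in $A$ such that every $b\leq a$ satisfies
\begin{equation}\label{eqn:coherence}
\begin{aligned}
b\in X_{t+u}&\iff b\in X_t\mathbin{\triangle}X_u,\\
b\in X_{\tau t}&\iff b+1\in X_t,\\
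b\in X_{t+\one}&\iff b\notin X_t.
\end{aligned}
\end{equation}
\end{defn}

\begin{prop}\label{prop:overspill} (Nonstandard elements give chains of quantifiers).

Suppose that $p=(t,u)$ and that $I(p)$ is defined.
\begin{enumerate}[leftmargin=*]
\item\label{prop:overspill:1} $I(p)$ is an initial segment of $A$ which contains a nonstandard element.
\item\label{prop:overspill:2} Suppose that $a\in I(p)$ is nonstandard. For $j\in\omega$, let $Q_j(v)$ be the truth value of $a-j\in X_v$. Then (\ref{eqn:add})-(\ref{eqn:neg}) hold at $(t,u)$ for every $j$.
\end{enumerate}
\end{prop}

\begin{proof}
By the definition of a coding, (\ref{eqn:coherence}) holds for every $b\in\omega$. If it holds for every $b\in A$, then $I(p)=A$. Otherwise, by Definition~\ref{defn:henkin}(\ref{defn:henkin:3}), there is a least $b$ at which it fails. This $b$ is nonstandard, and its predecessor is a nonstandard element of $I(p)$. This proves (\ref{prop:overspill:1}).

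For (\ref{prop:overspill:2}), all the elements $a-j$ exist because $a$ is nonstandard. The first and third lines of (\ref{eqn:coherence}), with $b=a-j$, give (\ref{eqn:add}) and (\ref{eqn:neg}). The second line, with $b=a-j-1$, gives (\ref{eqn:shift}).
\end{proof}

There need not be a nonstandard element which lies in every $I(p)$. We will use the next proposition to find one which lies in most of them.

\begin{prop}\label{prop:samples} (A random sample is rarely the least).

Suppose that $R$ is a Borel binary relation on $\Omega^2$, and that the set of $(p,q)$ with both $R(p,q)$ and $R(q,p)$ is null. Then there is a Borel set of tuples $\overline{p}=(p_1,\ldots,p_6)$, of positive measure, for each of which
\begin{equation}
E(\overline{p})=\{p: R(p,p_i)\mbox{ for all }1\leq i\leq 6\}
\end{equation}
has measure at most $1/7$.
\end{prop}

\begin{proof}
Choose $p_0,\ldots,p_6$ independently. For each $k\leq 6$, consider the event that $R(p_k,p_i)$ for all $i\neq k$. These seven events have the same measure, and any two of them have null intersection. So each has measure at most $1/7$. By Fubini's Theorem, the measure of $E(\overline{p})$ is a Borel function of $\overline{p}$ whose integral is at most $1/7$. Hence it cannot exceed $1/7$ almost everywhere.
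\end{proof}

\section{Proofs of Theorems~\ref{thm:main}-\ref{thm:small}}\label{sec:proofmain}

We use the Jankov-von Neumann Theorem in the following form: an analytic subset of $\Omega\times Z$, where $Z$ is Polish and all vertical sections are non-empty, contains the graph of a measurable function on $\Omega$. We also use Souslin's Theorem, that an analytic set with analytic complement is Borel.\footnote{\cite[Theorems 18.1, 14.11]{Kechris}.}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\pi:D\rightarrow M$ be an analytic presentation, and suppose that $\SSy(M)=P(\omega)$. The preimage of the cut $M'$ from Proposition~\ref{prop:cut} is a countable union of sections of the preimage of the order. So $\pi$ restricts to an analytic presentation of $M'$, and we may assume that $M\models\EA$. We regard $M$ as an inductive Henkin model as in Example~\ref{ex:arith}.

First we choose a coding. Consider the set of pairs $(t,d)\in\Omega\times D$ such that, for every $n\in\omega$, the $n$-th binary digit of $\pi(d)$ is $t(2n)$. By Proposition~\ref{prop:absolute} this set is a countable intersection of analytic sets, and so it is analytic. By fullness, all its vertical sections are non-empty. Hence it contains the graph of a measurable function $t\mapsto d(t)$, and this function is Borel on some Borel set $C$ of measure one. For $t\in C$, let $X_t$ be the set coded by $\pi(d(t))$. Let $C'$ be the set of pairs whose five images under (\ref{eqn:five}) are all in $C$. Then $C'$ is Borel and has measure one, and $I(p)$ is defined for every $p\in C'$.

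Second we check that the following sets are Borel, where $b$ is any element of $M$:
\begin{equation}
B_b=\{t\in C: b\in X_t\},\qquad R=\{(p,q)\in C'\times C': I(p)\subsetneq I(q)\}.
\end{equation}
The condition defining $B_b$ is a bounded formula in $b$ and the code of $X_t$. The condition defining $R$ says that some $a$ is in $I(q)$ but not in $I(p)$. If $q=(t,u)$, then the last line of (\ref{eqn:coherence}) puts any such $a$ in $X_t\cup X_{t+\one}$, so that $a$ is less than the code of one of these two sets. Hence this condition is a bounded formula in the ten codes associated with $p$ and $q$. By Proposition~\ref{prop:absolute}, and since Borel preimages of analytic sets are analytic, both $B_b$ and $R$ are analytic and have analytic complements. So they are Borel.

Third we choose a nonstandard element. The relation $R$ is asymmetric. By Proposition~\ref{prop:samples}, there are $p_1,\ldots,p_6\in C'$ such that $E(\overline{p})$ has measure at most $1/7$. By Proposition~\ref{prop:overspill}(\ref{prop:overspill:1}), there is a nonstandard $a$ which lies in all six segments $I(p_i)$. If $p\in C'$ and $a\notin I(p)$, then $I(p)\subsetneq I(p_i)$ for each $i$, and so $p\in E(\overline{p})$. Therefore $a\in I(p)$ outside a set of measure at most $1/7$.

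Finally, let $Q_j$ be the characteristic function of $B_{a-j}$. These are Borel quantifiers, and by Proposition~\ref{prop:overspill}(\ref{prop:overspill:2}) they satisfy (\ref{eqn:add})-(\ref{eqn:neg}) outside a set of measure at most $1/7$. This contradicts Proposition~\ref{prop:chain}.
\end{proof}

For the next proof, recall that a non-empty tree on $\omega$ is \emph{superperfect} if each node has an extension with infinitely many immediate successors. Kechris showed that an analytic subset of $\omega^\omega$ is either eventually dominated by a single function or contains all the branches of a superperfect tree.\footnote{\cite{Kechris77}. The coding by three branches which we use below follows Veli\v{c}kovi\'c-Woodin \cite{VW}.}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
As before, we may assume that $M\models\EA$. By Proposition~\ref{prop:absolute}, the set of pairs $(r,d)$ such that $r$ gives the standard digits of $\pi(d)$ is analytic. Its projection $\SSy(M)$ is therefore analytic. We show that the failure of any of the remaining claims would make $\SSy(M)$ full, contrary to Theorem~\ref{thm:main}. We use the closure properties from Proposition~\ref{prop:cut} throughout.

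For (\ref{thm:small:1}), note that $\SSy(M)$ is a group under symmetric difference and contains all finite sets. Being analytic, it is measurable and has the Baire property. If it were not null or not meager, then by the theorems of Steinhaus and Pettis it would contain a neighborhood of the empty set. Together with the finite sets, such a neighborhood generates $P(\omega)$.

For (\ref{thm:small:2}), let $H$ be the analytic set of strictly increasing functions whose range is in $\SSy(M)$. Every function whose graph is in $\SSy(M)$ is dominated by a member of $H$. So if (\ref{thm:small:2}) fails, then $H$ contains all the branches of a superperfect tree.

Given $z\in\{1,2\}^\omega$, let $i_0=0$ and let $i_{k+1}=i_k+z(k)$ modulo $3$, so that $i_{k+1}\neq i_k$. Begin with three copies $s_0,s_1,s_2$ of one infinitely branching node of the tree. At stage $k$, extend $s_{i_k}$ by an entry greater than all the entries so far used in any of the three sequences, and then extend it further to an infinitely branching node. In the limit, the range of each $s_i$ is either finite or the range of a member of $H$, and so it is in $\SSy(M)$. Beyond the initial node the three ranges are disjoint. When their union is listed in increasing order, it falls into consecutive non-empty blocks which come from $s_{i_0},s_{i_1},s_{i_2},\ldots$ in turn. Hence the three ranges together compute $z$. Since $z$ was arbitrary, $\SSy(M)$ is full.

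For (\ref{thm:small:3}), any $z\in 2^\omega$ is computable from a perfect tree together with the branch which turns in direction $z(k)$ at its $k$-th splitting node.
\end{proof}

\section{Proof of Theorem~\ref{thm:choice}}\label{sec:proofchoice}

Let $\mathbb{B}$ denote the measure algebra on $2^{\omega_1}$, as computed in whichever model we are forcing over. A point is \emph{random} over a model if it avoids every null Borel set coded in that model. We use the following standard facts, in which $z$ is a real of $V[G]$:\footnote{See Kunen \cite{Kunen} and Bartoszy\'nski-Judah \cite[Chapter 3]{BJ}. The first fact rests on Maharam's classification of measure algebras.}
\begin{enumerate}[leftmargin=*, label=(R\arabic*), ref=R\arabic*]
\item\label{r:factor} $V[G]$ is a $\mathbb{B}$-generic extension of $V[z]$.
\item\label{r:homog} $\mathbb{B}$ is weakly homogeneous, so every statement with parameters from the ground model has Boolean value $0$ or $1$.
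\item\label{r:names} Every $\mathbb{B}$-name for a real is forced to equal a Borel function, coded in the ground model, of countably many coordinates of the generic.
\item\label{r:positive} Every Borel set of positive measure coded in $V[z]$ contains a point of $V[G]$ which is random over $V[z]$.
\item\label{r:fubini} If $q\in V[z]$ is random over $V$, and $p$ is random over $V[z]$, then $(p,q)$ is random over $V$.
\end{enumerate}

The next proposition takes over the role which Souslin's Theorem had in \S\ref{sec:proofmain}. It too obtains a Borel definition from invariance, this time invariance across generic extensions. The argument is Solovay's.\footnote{\cite{Solovay}.}

\begin{prop}\label{prop:solovay} (Definable sets are Borel on random points).

Suppose that $z$ is a real of $V[G]$, and that $\psi(t)$ is a formula whose parameters are ordinals and reals of $V[z]$. Then there is a Borel set $B$ coded in $V[z]$ such that, for every $t\in V[G]$ which is random over $V[z]$, we have $\LR\models\psi(t)$ iff $t\in B$. Here $t$ may range over any finite power of $\Omega$.
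\end{prop}

\begin{proof}
By (\ref{r:factor}) and (\ref{r:homog}), the statement $\LR\models\psi(t)$ holds in $V[G]$ iff $V[z][t]$ satisfies ``$\mathbb{B}$ forces that $\LR\models\psi(t)$.'' Let $B$ represent the Boolean value of the quoted statement in the algebra for adding one random point to $V[z]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:choice}]
In $\LR$ there is a surjection $\Phi$ from $\mathrm{Ord}\times\Omega$ onto the universe which is definable without parameters. Suppose that $\mathcal{A}=(A,<,S)=\Phi(\alpha_0,z_0)$ is a nonstandard inductive Henkin model with a full standard system. By (\ref{r:factor}) we may replace $V$ by $V[z_0]$, and so assume that $z_0\in V$. By (\ref{r:homog}), it is then forced by every condition that $\Phi(\alpha_0,z_0)$ is such a model.

First we choose a coding. Let $\dot{r}$ name the set of $n<\omega$ at which the generic function takes the value $1$. By the maximal principle there is a name $\dot{y}$ for a real such that it is forced that, for some $\alpha$, the set $\Phi(\alpha,\dot{y})$ belongs to $S$ and meets $\omega$ in $\dot{r}$. By (\ref{r:names}), the name $\dot{y}$ depends on the coordinates in $\omega$ and on a countably infinite set of further coordinates. Let $\dot{t}$ list the values of the generic at the former in its even places, and at the latter in its odd places. Then it is forced that $e(\dot{t})=\dot{r}$ and that $\dot{y}=d(\dot{t})$, where $d$ is a Borel function coded in $V$.

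Let $\psi(t)$ say that, for some $\alpha$, the set $\Phi(\alpha,d(t))$ belongs to $S$ and meets $\omega$ in $e(t)$. It is forced that $\LR\models\psi(\dot{t})$, and the coordinates not used in $\dot{t}$ form a $\mathbb{B}$-generic over $V[\dot{t}\,]$. So the Boolean value in the proof of Proposition~\ref{prop:solovay} is $1$. It follows that $\LR\models\psi(t)$ for every $t\in V[G]$ which is random over $V$. Whenever $\psi(t)$ holds, let $X_t=\Phi(\alpha,d(t))$ for the least suitable $\alpha$. This coding is definable in $\LR$ from ordinals and reals of $V$. The maps in (\ref{eqn:five}) preserve randomness, so $I(p)$ is defined for every $p$ which is random over $V$.

Second we choose a nonstandard element. By Proposition~\ref{prop:solovay}, there is a Borel relation $R$ coded in $V$ such that
\begin{equation}\label{eqn:R}
R(p,q)\iff I(p)\subsetneq I(q)
\end{equation}
whenever $(p,q)$ is random over $V$. The set on which both $R(p,q)$ and $R(q,p)$ hold contains no random point, and so it is null by (\ref{r:positive}). Apply Proposition~\ref{prop:samples} in $V$, and then (\ref{r:positive}), to obtain a tuple $\overline{p}=(p_1,\ldots,p_6)$ which is random over $V$ and for which $E(\overline{p})$ has measure at most $1/7$. By Proposition~\ref{prop:overspill}(\ref{prop:overspill:1}), there is a nonstandard $a$ which lies in all six segments $I(p_i)$. Write $a=\Phi(\alpha_1,z_1)$, and let $z$ be a real which codes $z_1$ and $\overline{p}$.

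Finally, by Proposition~\ref{prop:solovay}, for each $j\in\omega$ there is a Borel quantifier $Q_j$ coded in $V[z]$ such that $Q_j(t)$ is the truth value of $a-j\in X_t$ whenever $t$ is random over $V[z]$. Suppose that $p$ is random over $V[z]$ and is not in $E(\overline{p})$. Then $R(p,p_i)$ fails for some $i$. By (\ref{r:fubini}) and (\ref{eqn:R}), we have $I(p_i)\subseteq I(p)$, and so $a\in I(p)$. By Proposition~\ref{prop:overspill}(\ref{prop:overspill:2}), the equations (\ref{eqn:add})-(\ref{eqn:neg}) hold at $p$.

Thus, for each $j$, the set of $p\notin E(\overline{p})$ at which one of these equations fails is a Borel set coded in $V[z]$ which contains no point random over $V[z]$. By (\ref{r:positive}) it is null. So each equation holds outside a set of measure at most $1/7$. This contradicts Proposition~\ref{prop:chain}, applied in $V[G]$.
\end{proof}

\section{Further Questions}\label{sec:further}

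Three questions are left open by these arguments.

First, which analytic Scott sets are standard systems of Borel models? Theorem~\ref{thm:small} gives necessary conditions, and Proposition~\ref{prop:uncountable} shows that countability is not among them. I do not know whether every analytic Turing ideal other than $P(\omega)$ is at least contained in such a standard system.

Second, which countable complete theories have $\omega$-saturated Borel models? Our proof uses both a linear order, in Proposition~\ref{prop:samples}, and the ability to code arbitrary subsets of an infinite set. This suggests looking first at theories which lack either the strict order property or the independence property.

Third, does Theorem~\ref{thm:choice} hold with Cohen reals in place of random reals? Measure allowed us to find one nonstandard element which works for most pairs. The direct analogue for category gives only an element which works on a non-meager set of pairs, and this is not enough for Proposition~\ref{prop:chain}.

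\end{document}
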